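\documentclass{IEEEtran}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{xspace}
\usepackage[boxed]{algorithm}
\usepackage{algorithmic}

\renewcommand{\paragraph}[1]{\vspace{1mm}\noindent{\bf #1}}
\newcommand{\Sd}{Shortcut-by-Degree\xspace}
\newcommand{\St}{Shortcut-by-Table\xspace}
\newcommand{\Hook}{\mbox{\sc hook}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title{Finding Connected Components in Map-Reduce\\ in $O(\log d+\sqrt{\log\log n})$ Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How many map-reduce rounds does it take to find the connected components of a graph with $n$ vertices, $m$ edges and diameter $d$, if a round may communicate only $O(n+m)$ words and a machine holds only $O(n^\delta)$ of them? Rastogi et al.\ used $O(\log n)$ rounds with linear communication. Since 2019 the best bound has been $O(\log d+\log\log n)$, due to Behnezhad et al.

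We give a randomized algorithm that takes $O(\log d+\sqrt{\log\log n})$ rounds with high probability, for every fixed $\delta>0$ and without knowing $d$. This is $o(\log\log n)$ for all $d=(\log n)^{o(1)}$. It is $O(\log d)$ for all $d\ge 2^{\sqrt{\log\log n}}$, where earlier algorithms needed $d\ge(\log n)^{\Omega(1)}$. The algorithm preprocesses sparse random samples of the edges and uses them to shorten paths through vertices of high degree. Whether $O(\log d)$ rounds suffice for all $d$ remains open.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Suppose that a graph is far too large for one machine, but that its components have small diameter. How few map-reduce rounds suffice to find those components? Two costs matter: the number of rounds, and the number of words communicated in a round. Either is easy to lower at the expense of the other. Let the graph have $n$ vertices and $m$ edges, and let $d$ be the largest diameter of a component. Passing the smallest label along the edges uses linear communication but $\Theta(d)$ rounds. Repeatedly joining vertices at distance two uses $O(\log d)$ rounds but can create $\Theta(n^2)$ edges.

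Rastogi, Machanavajjhala, Chitnis and Das Sarma~\cite{RMCD} achieved $O(\log n)$ rounds with linear communication,\footnote{In~\cite{RMCD}, $n$ is the size of the largest component. We follow the later literature and let $n$ count all vertices.} and conjectured that their Hash-to-Min algorithm needs only $O(\log d)$ rounds. Andoni et al.~\cite{ASSWZ} refuted this conjecture and gave a different algorithm with $O(\log d\cdot\log\log n)$ rounds. Behnezhad et al.~\cite{BDELM} improved the bound to $O(\log d+\log\log n)$. That bound has remained the best known for general graphs (see, e.g.,~\cite{CQ}), and it has been described as conjecturally optimal~\cite{FGG}.

This paper lowers the additive term to $\sqrt{\log\log n}$.

To see where $\log\log n$ comes from, suppose that each remaining vertex has a \emph{budget} of $b$ words. A vertex with few neighbors can afford to join them in pairs, which shortens the paths through it. A vertex with many neighbors instead merges with them, which raises the budget to $b^{1+\epsilon}$. The second outcome can occur $\log\log n$ times before any path becomes shorter. We replace it by a much stronger one: after $O(k)$ rounds of preparation, where $k\ge\log d$, a vertex either shortens the paths through it or raises its budget to $b^{2^k}$. The total is $O(k+(\log\log n)/k)$ rounds.

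The new step uses the small diameter in the following way. Fix a breadth-first search tree, which the algorithm never computes, and follow the neighbors of a high-degree vertex toward the root. Their paths must merge. Hence the neighbors lie below a few tree vertices, each of which either is a neighbor itself or is reached along many disjoint paths. One of these paths survives in a sparse random sample of the edges. Samples are small, so we can preprocess them for all budgets at once. The preprocessing either finds a vertex of much larger budget, or lets the surviving neighbors agree on a name for their common ancestor. In the second case almost all neighbors can be replaced by a few names, and it is affordable to join those in pairs.

\paragraph{Contributions and Outline:}
\begin{itemize}
\item We describe a general algorithm that is parameterized by a \emph{shortcut rule}, and recover the known trade-off with a simple rule, \Sd. (Sections~\ref{sec:general} and~\ref{sec:degree})
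\item We introduce \emph{label tables}, show how they compress neighborhoods, and obtain a faster rule, \St. (Sections~\ref{sec:tables}--\ref{sec:tablerule})
\item We combine the two rules to find the components in $O(\log d+\sqrt{\log\log n})$ rounds, with $O(n+m)$ total memory and $O(n^\delta)$ memory per machine. With total memory $M$, the additive term becomes $\sqrt{\log\log_{2M/n}n}$. (Theorem~\ref{thm:main} in Section~\ref{sec:scaling})
\end{itemize}
Section~\ref{sec:related} reviews earlier work, Section~\ref{sec:conclusions} says what is left open, and the Appendix holds the two longest proofs.

\section{Related Work}
\label{sec:related}

\begin{table}[t]
\centering
\begin{tabular}{|l|c|c|}
\hline
Algorithm & Rounds & Words per round\\ \hline
Label propagation~\cite{KTF} & $O(d)$ & $O(n+m)$\\
Hash-to-All~\cite{RMCD} & $O(\log d)$ & superlinear\\
Hash-Greater-to-Min~\cite{RMCD} & $O(\log n)$ & $O(n+m)$\\
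Andoni et al.~\cite{ASSWZ} & $O(\log d\cdot\log\log n)$ & $O(n+m)$\\
\cite{BDELM,CC,FGG} & $O(\log d+\log\log n)$ & $O(n+m)$\\
Forests only~\cite{BLMOU} & $O(\log d)$ & $O(n+m)$\\ \hline
{\bf Theorem~\ref{thm:main}} & $O(\log d+\sqrt{\log\log n})$ & $O(n+m)$\\ \hline
\end{tabular}
\caption{Bounds for graphs with $n$ vertices, $m$ edges and diameter $d$.}
\label{table:related}
\end{table}

Table~\ref{table:related} compares the bounds. We discuss the two relevant models and then the ideas that we borrow.

\subsection{Parallel Random Access Machine (PRAM)}
Shiloach and Vishkin~\cite{SV} find components in $O(\log n)$ time by hooking and pointer jumping. Liu, Tarjan and Zhong~\cite{LTZ} reach $O(\log d+\log\log_{m/n}n)$ time, and Farhadi, Liu and Shi~\cite{FLS} give a linear-work algorithm whose time depends on the spectral gap. Our algorithm relies on sorting in a constant number of rounds, and we make no claim about the PRAM.

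\subsection{Map-reduce Model}
The closest work is that of Behnezhad et al.~\cite{BDELM}, whose bound is $O(\log d+\log\log_{m/n}n)$. Coy and Czumaj~\cite{CC} made it deterministic, and Fischer, Giliberti and Grunau~\cite{FGG} reduced the local computation. Balliu et al.~\cite{BLMOU} removed the additive term on forests. Theorem~\ref{thm:main} is asymptotically faster than all general bounds in Table~\ref{table:related} with linear communication whenever $d=\omega(\sqrt{\log\log n})$ and $d=(\log n)^{o(1)}$.

Lower bounds rest on the conjecture that telling one cycle from two takes $\Omega(\log n)$ rounds. It implies that $\Omega(\log d)$ rounds are needed when $d\ge(\log n)^{1+\Omega(1)}$~\cite{BDELM}. Coy and Czumaj~\cite{CC} extend this to smaller $d$, for the variant in which the input may also contain components of larger diameter.

\subsection{Borrowed Techniques}
Levels and budgets come from~\cite{ASSWZ,BDELM}. Sections~\ref{sec:general} and~\ref{sec:degree} recast that work in the form we need, and Lemma~\ref{lem:paths} is a variant of the path potentials of~\cite{BDELM,LTZ}. Lemma~\ref{lem:basic} uses random mating~\cite{Reif} and the usual random dominating set~\cite{AS}, and compares many trials at once as in~\cite{CC,FGG}. We guess the diameter as in~\cite{BLMOU}.

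Solving a random sample of the edges first is the idea of Karger, Klein and Tarjan~\cite{KKT}. Our label tables combine ball growing~\cite{Awerbuch} with Cohen's lists of lowest-ranked vertices~\cite{Cohen}. Their nested neighborhoods are close in spirit to low hop emulators~\cite{ASZ}. The compression step uses the union bound known as Occam's razor~\cite{BEHW} and, like Clarkson's algorithm~\cite{Clarkson}, is repeated on the constraints that it violates.

\section{Connected Components on Map-Reduce}
\label{sec:algos}

We use the standard formalization of map-reduce as massively parallel computation~\cite{KSV,GSZ}. A word has $\Theta(\log n)$ bits. For a fixed $\delta\in(0,1)$, each machine stores, sends and receives $O(n^\delta)$ words per round. By \emph{memory} we mean the total over all machines, which also bounds the communication per round.

Apart from standard tail bounds, we rely on one published result: $N\le n^{O(1)}$ words can be sorted, and their prefix sums computed, in $O(1)$ rounds and $O(N)$ memory~\cite{GSZ}. In the usual way this lets us remove duplicates, aggregate by key, sample from lists, and join two relations. Each operation takes $O(1)$ rounds and memory linear in its input and output, and the output size can be counted beforehand.

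\paragraph{Conventions} In this section $G$ is a graph with at most $n$ vertices and at most $M$ edges, where $n\le M\le n^2$. The integer $k$ satisfies $k_0\le k=O(\log n)$, and
\[ D=2^k \]
is an upper bound on the diameter of every component of $G$. Here $k_0$ is a large absolute constant, and we use without comment inequalities that hold for large $k$ and $n$. Logarithms have base two, and we ignore the rounding of large parameters. An event holds \emph{with high probability} (w.h.p.) if it fails with probability at most $n^{-c}$, for any prescribed constant $c$. We take union bounds over polynomially many such events.

\begin{lemma}\label{lem:basic}
In a graph with $N$ vertices, each of the following can be done w.h.p.\ in $O(1)$ rounds and linear memory.
\begin{enumerate}
\item[(a)] If no vertex is isolated, merge vertices into neighbors so that at most $7N/8$ remain.
\item[(b)] Given $\theta\ge3$, find a set $P$ of at most $2N(1+\ln\theta)/\theta$ vertices such that every vertex of degree at least $\theta$ is in $P$ or adjacent to $P$.
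\end{enumerate}
\end{lemma}
\begin{proof}
For (a), each vertex fixes a neighbor and draws a fair bit. A vertex with bit $0$ merges into its fixed neighbor if that neighbor has bit $1$. This removes $N/4$ vertices in expectation, and so at least $N/8$ with probability at least $1/7$.

For (b), each vertex draws a bit that is $1$ with probability $(\ln\theta)/\theta$. Let $P$ contain these vertices and every vertex of degree at least $\theta$ that has no such neighbor. Its expected size is at most $N(1+\ln\theta)/\theta$, so it is small enough with probability at least $1/2$.

A trial needs one bit per vertex, so $O(\log n)$ independent trials fit in $O(1)$ words per vertex or edge. Every machine keeps one counter per trial. We add up the counters and use the best trial.
\end{proof}

\subsection{The General Algorithm}
\label{sec:general}

\begin{algorithm}[t]
\caption{General Algorithm}
\begin{algorithmic}[1]
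\STATE {\bf Input:} $G$ or a subgraph of $G$, a top level $h\ge1$, and a shortcut rule.
\STATE Let $F$ be the input without its isolated vertices. Each node has level $0$ and is its own host.
\FOR{each phase}
\STATE Apply $\Hook(32)$ to $F$.
\STATE For all $i<h$ in parallel, apply the rule to the subgraph induced by level $i$, and add the result to $F$.
\STATE Apply $\Hook(65)$ to $F$.
\ENDFOR
\end{algorithmic}
\label{algo:general}
\end{algorithm}

Algorithm~\ref{algo:general} maintains a graph $F$, whose vertices we call \emph{nodes}. Each node has a \emph{level} in $\{0,\dots,h\}$ and a \emph{host}, which is a vertex of $G$. Adjacent nodes always have hosts in the same component of $G$. We refer to that component as the component of the node.

In $\Hook(\rho)$, every node $v$ finds the node $f(v)$ of highest level within distance $\rho$, with ties broken by identifier. Each edge $uv$ is then replaced by $f(u)f(v)$. Loops, duplicate edges and nodes outside the image of $f$ are deleted. This takes $O(\rho)$ rounds and increases neither the number of edges nor the number of nodes of any level.

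\begin{definition}[Shortcut rule]\label{def:rule}
A shortcut rule receives a graph $H$ on nodes of level $i$. It returns a supergraph $H^+$ whose additional nodes have level $i+1$ and whose edges join nodes of the same component. For every node $v$ of $H$, at least one of the following holds.
\begin{enumerate}
\item[(i)] $H^+$ has a node of level $i+1$ within distance $65$ of $v$.
\item[(ii)] Every node within distance $32$ of $v$ in $H$ is within distance $4$ of $v$ in $H^+$.
\end{enumerate}
\end{definition}

Let $g$ be the composition of the two hooking maps of a phase. A node $v$ is \emph{quiet} in the phase if it is below the top level and $g(v)$ has the same level as $v$. We write $F_t$ for the graph after $t$ phases, and $\varphi_t(x)$ for the node of $F_t$ to which the input vertex $x$ has been mapped. This node is in the component of $x$.

\begin{lemma}[One phase]\label{lem:phase}
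The map $g$ never lowers a level or increases a distance. If $v$ is quiet and has level $\ell$, then every node $u$ within distance $32$ of $v$ has level at most $\ell$. Moreover, $g(v)$ and $g(u)$ are joined by a walk of at most $4$ edges whose nodes have level at least $\ell$.
\end{lemma}
\begin{proof}
The first claim holds for each hooking map. Write $g=f_2\circ f_1$, and let $v$ be quiet. No node within distance $32$ of $v$ has level above $\ell$, since otherwise $f_1(v)$ would have such a level. Every such node sees $v$, so $f_1$ maps it to level at least $\ell$. After the rule is applied, no node within distance $65$ of $f_1(v)$ has level above $\ell$, since $g(v)$ has level $\ell$.

It follows that $f_1$ maps a shortest path from $v$ to $u$ into the subgraph $H$ of level $\ell$, and that (i) fails for $f_1(v)$. By (ii), $H^+$ has a path of at most $4$ edges from $f_1(v)$ to $f_1(u)$. Its image under $f_2$ is the required walk.
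\end{proof}

\begin{lemma}[Paths]\label{lem:paths}
Let $x$ and $x'$ be joined by a path of at most $D$ edges in the input, and let $t\ge k+6h$. Then $\varphi_t(x)$ and $\varphi_t(x')$ are within distance $15$ in $F_t$, or both are at the top level.
\end{lemma}
\begin{proof}
We maintain a walk between the images of $x$ and $x'$, starting with the given path. If it ever has fewer than $16$ edges, we are done. Give an edge weight $64^{-\ell}$ if its lower end has level $\ell<h$, and weight $0$ if both ends are at the top level. We claim that every phase halves the weight of the walk.

Cut the walk into blocks of $16$ to $31$ edges, and consider a block whose lowest level is $\ell$. If $\ell=h$, its image has weight $0$. Otherwise there are two cases.
\begin{itemize}
\item No node of level $\ell$ in the block is quiet. The block had weight at least $64^{-\ell}$, and its image under $g$ has weight at most $31\cdot64^{-\ell-1}$.
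\item Some node $v$ of level $\ell$ in the block is quiet. By Lemma~\ref{lem:phase}, the whole block has level $\ell$, so its weight is at least $16\cdot64^{-\ell}$. The same lemma joins the images of its ends through $g(v)$ by a walk of weight at most $8\cdot64^{-\ell}$.
\end{itemize}
This proves the claim. The initial weight is at most $2^k$, so after $k+6h$ phases it is at most $64^{-h}$. That is less than any positive edge weight, so the whole walk is at the top level.
\end{proof}

When the input is $G$, we finish with an \emph{export} step. Each non-isolated vertex $x$ selects, among the nodes $\varphi_t(x')$ within distance $15$ of $\varphi_t(x)$, the one of highest level, with ties broken by identifier. Vertices that select the same node are merged.

\begin{theorem}[Correctness]\label{thm:general}
After $k+6h$ phases on $G$, the export step merges only vertices of the same component. Every non-isolated vertex of the resulting graph is a node of the top level.
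\end{theorem}
\begin{proof}
The first claim follows from the invariant on hosts. Consider a component of $G$. If one of its vertices is mapped to the top level, then by Lemma~\ref{lem:paths} all of its vertices select top-level nodes. Otherwise all of its images are within distance $15$ of one another. They then select the same node, and the component becomes an isolated vertex.
\end{proof}

Merging vertices within components increases neither the diameter nor the number of edges, so the result can be used as a new input.

\subsection{\Sd Algorithm}
\label{sec:degree}

Given $b$, the budget of level $i$ is $b_i=b^{(129/128)^i}$, and the top level is $h=600k$. Note that $b_h\ge b^{D^6}$.

At level $i$, put $\theta=b_i^{1/64}$. Call a node of $H$ \emph{heavy} if its degree is at least $\theta$, and \emph{light} otherwise. Find a set $P$ by Lemma~\ref{lem:basic}(b), and attach to each $p\in P$ a new node of level $i+1$ with the same host. Then join every light node to all nodes within distance $32$ of it in the subgraph induced by the light nodes.

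This is a shortcut rule. If a heavy node lies within distance $32$ of $v$, then a new node lies within distance $34$. Otherwise $v$ becomes adjacent to every other node within distance $32$.

\begin{theorem}[\Sd]\label{thm:degree}
Let $b\ge D$, and let the input have at most $M'$ edges and at most $M'/b$ non-isolated vertices, where $M'\le M$. W.h.p., up to $10^4k$ phases can be run in $O(1)$ rounds each and $O(M')$ memory, and they create at most $M'/b^{D^6}$ nodes of the top level.
\end{theorem}
\begin{proof}
Let $N_i$ be the number of nodes of level $i$ that ever exist. We show that $N_i\le M'/b_i$, which holds for $i=0$. Since $\theta\ge2^{k/64}$,
\[ N_{i+1}\le 10^4k\cdot\frac{2(1+\ln\theta)}{\theta}\,N_i\le\frac{N_i}{\sqrt\theta}\le\frac{M'}{b_{i+1}}. \]
A light node starts $O(\theta^{32})=O(\sqrt{b_i})$ walks of at most $32$ edges through light nodes, and these are listed by $32$ joins. A phase therefore uses and adds $\sum_iO(M'/\sqrt{b_i})=O(M'/\sqrt b)$ further words. Over all phases this is $O(M')$.
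\end{proof}

\subsection{Label Tables}
\label{sec:tables}

The faster rule consults tables that are computed before its first phase. Their parameter $s$ will always satisfy
\begin{equation}\label{eq:s}
(D\log n)^D\le s\le\sqrt M .
\end{equation}
In particular, $s$ exceeds every fixed power of $D\log n$ that occurs below.

\begin{definition}[Label table]
A label table with parameter $s$ consists of
\begin{itemize}
\item a \emph{sample} $S$, which keeps each edge of $G$ independently with probability $1/s$;
\item a set $W$ of \emph{high} vertices; and
\item for each vertex $x$, a list $A(x)$ of at most $s$ vertices from the component of $x$ in $G$.
\end{itemize}
The table is \emph{valid} if every vertex $a$ has a \emph{name} $c(a)$, itself a vertex, such that $A(x)$ contains $c(a)$ or a high vertex whenever $\dist_S(x,a)\le D$.
\end{definition}

The names are used only in the analysis. The components of $S$ may have large diameter. If $x$ is isolated in $S$, then $A(x)=\{x\}$ and $c(x)=x$, and this list is not stored.

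\begin{theorem}[Tables]\label{thm:table}
Under (\ref{eq:s}), a valid label table with $|W|\le2M/s^{D^5}$ can be built w.h.p.\ in $O(k)$ rounds and $O(M/s^{1/4})$ memory beyond that which holds $G$.
\end{theorem}

The proof is in Appendix~\ref{app:table}. It runs \Sd on $S$ and uses $O(k)$ quiet phases as the digits of a binary counter. This gives $2^{\Theta(k)}$ nested neighborhoods of each vertex $a$. If two consecutive ones have comparable size, a random element of the smaller one serves as $c(a)$. Otherwise the last one is so large that it contains a high vertex.

\subsection{Compressing Neighborhoods}
\label{sec:compress}

A \emph{set system} consists of \emph{clients}. Each client $y$ has a nonempty set $Y$ of nodes from a single component, called its \emph{servers}. An \emph{incidence} is a pair $(y,u)$ with $u\in Y$. To \emph{mark} a client is to give it a high vertex from the component of its servers. We want a map $z$ that sends each server to a server of the same component, such that $z(Y)$ is small for unmarked clients. We call any such map \emph{admissible}, and extend it by the identity to all other nodes.

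\begin{theorem}[Compression]\label{thm:compress}
Consider a set system with at most $N$ clients, at most $N$ servers and $I$ incidences. Suppose that a table with parameter $s$ was built by Theorem~\ref{thm:table} independently of the system, and let $w\ge s^{3D^2}$. In $O(1)$ rounds and $O(I+Nw^{10})$ further memory, we can mark some clients and find an admissible map $z$ and sets $Z(y)$ of size at most $w^{10}$ with the following property. W.h.p., at most $5I/w$ incidences $(y,u)$ with $y$ unmarked have $z(u)\notin Z(y)$.
\end{theorem}

This is the only place where the new rule exploits the small diameter of $G$ to save memory. The proof is in Appendix~\ref{app:compress}.

\begin{example}
Suppose that a client $y$ has very many servers, all adjacent in $G$ to one vertex $a$. About one in $s$ of these edges is in $S$. By reading the lists of a few random servers, $y$ therefore sees $c(a)$ or a high vertex. It can offer what it saw to all of its servers, including those whose edge to $a$ was not sampled. The difficulty is that a server has many clients and must choose one name that suits almost all of them.
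\end{example}

\begin{corollary}\label{cor:compress}
Consider a set system with at most $N$ clients and at most $N$ servers, in which every set has size at most $\Delta$, where $\Delta\ge s^{60D^2}$. Using $40$ independent tables, $O(1)$ rounds and $O(N\Delta)$ memory, we can mark some clients and find an admissible map $z$ such that, w.h.p.,
\[ \sum_{y\text{ unmarked}}|z(Y)|^2=O(N\Delta). \]
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:compress} with $w=\Delta^{1/20}$. Form a new system from the pairs $(y,z(u))$ with $y$ unmarked and $z(u)\notin Z(y)$, and repeat with a fresh table, $40$ times in all. Let $z$ be the composition of the $40$ maps.

At most $N\Delta(5/w)^{40}\le N$ incidences remain at the end. Say that $r(y)\le\Delta$ of them belong to $y$. The other servers of an unmarked client $y$ were sent into one of its $40$ sets $Z(y)$, and later maps cannot enlarge the image of such a set. Hence $|z(Y)|\le40\sqrt\Delta+r(y)$. Finally, $\sum_yr(y)^2\le\Delta\sum_yr(y)\le N\Delta$.
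\end{proof}

We now use compression to shorten paths. Nodes of different degrees need different maps, so two consecutive clients on a path may send a common server to different places. A second application of the corollary reconciles them.

\begin{lemma}[Halving]\label{lem:halve}
Let $\Delta_0=s^{60D^2}$. Let $H$ be a graph with at most $M$ nodes and $m'$ edges, each joining nodes of the same component. Using $O(\log n)$ independent tables and $O(1)$ rounds, we can mark some nodes and add edges within components, so that the ends of every path with $r$ edges and no marked node come within distance $\lfloor(r+3)/2\rfloor$. W.h.p., the new graph has at most $\Delta_0^2m'$ edges, and the memory used is $O(\Delta_0^2m')$.
\end{lemma}
\begin{proof}
Let $f(x)$ be a node of largest degree among $x$ and its neighbors. Each non-isolated node $y$ is a client, with
\[ Y=\{f(x): x\text{ is adjacent to }y\}. \]
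Then $|Y|\le\deg(y)$, and every server of $y$ has degree at least $\deg(y)$. Class $0$ consists of the clients of degree below $\Delta_0$. For $j\ge1$, class $j$ consists of those with degree in $[\Delta_j/2,\Delta_j)$, where $\Delta_j=2^j\Delta_0$. There are $\lambda=O(\log n)$ classes. Let $z_0$ and $z'_0$ be the identity.

\emph{First application.} A class $j\ge1$ has at most $4m'/\Delta_j$ clients and at most as many servers. Corollary~\ref{cor:compress} gives a map $z_j$ for which the sum of $|z_j(Y)|^2$ over the unmarked clients of the class is $O(m')$.

\emph{Second application.} Give client $y$ the set $Y'=\bigcup_iz_i(Y)$. In class $j\ge1$ these sets have size at most $\lambda\Delta_j$ and contain at most $4\lambda m'/\Delta_j$ servers in total. Corollary~\ref{cor:compress} gives a map $z'_j$ for which the sum of $|z'_j(Y')|^2$ over the unmarked clients of the class is $O(\lambda^2m')$.

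For every client $y$ that was not marked in either application, let $j$ be its class and put
\[ C(y)=z'_j(Y')\ \cup\ \bigcup_iz'_i(z_j(Y)). \]
Join all pairs in $C(y)\cup\{y\}$. Since $|C(y)|\le|z'_j(Y')|+\lambda|z_j(Y)|$, a class $j\ge1$ adds $O(\lambda^2m')$ edges. In class $0$ we have $|C(y)|\le2\lambda\deg(y)$, so it adds $O(\lambda^2\Delta_0m')$ edges. The edges and the memory thus total $O(\lambda^3\Delta_0m')$, which is below $\Delta_0^2m'$.

Let $y_1,x,y_2$ be a path in which $y_1$ and $y_2$ are unmarked, with classes $j_1$ and $j_2$. Both have the server $u=f(x)$. The node $z'_{j_2}(z_{j_1}(u))$ lies in $C(y_1)$, because $u\in Y_1$. It also lies in $C(y_2)$, because $z_{j_1}(u)\in Y'_2$. So $C(y_1)$ and $C(y_2)$ intersect.

Now let $x_0,\dots,x_r$ be a path with no marked node. If $r$ is even, choose $c_i\in C(x_{i-1})\cap C(x_{i+1})$ for each odd $i$. Then $x_0,c_1,c_3,\dots,c_{r-1},x_r$ is a walk of at most $r/2+1$ edges. If $r$ is odd, do this for the first $r-1$ edges and keep the last one.
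\end{proof}

\subsection{\St Algorithm}
\label{sec:tablerule}

Given $\beta$, the budget of level $i$ is $\beta_i=\beta^{D^i}$, and the top level is $h=k$. Level $i$ uses tables with parameter $s_i=\beta_i^{1/D^3}$. Every call to Theorem~\ref{thm:compress} has its own table. All tables are built from $G$, independently and in parallel, before the first phase. We build none for levels with $\beta_i>M$, which will turn out to be empty. On the graph $H$ of level $i$, the rule has three steps.

\begin{enumerate}
\item \emph{Sparsify.} Apply Theorem~\ref{thm:compress} with $w=\beta_i^{1/20}$. The clients are the non-isolated nodes, and their servers are their neighbors. Let $H_1$ have an edge from each server $u$ to $z(u)$, and an edge from $y$ to $z(u)$ for each incidence $(y,u)$ with $y$ unmarked.
\item \emph{Halve.} Apply Lemma~\ref{lem:halve} five times, obtaining $H_1\subseteq H_2\subseteq\dots\subseteq H_6$.
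\item \emph{Raise.} Each marked node keeps one of its high vertices. For each high vertex kept, create a node of level $i+1$ with that host and join it to the nodes that kept it.
\end{enumerate}
The graph $H^+$ consists of $H$, $H_6$ and the additions of step~3.

\begin{lemma}
\St is a shortcut rule.
\end{lemma}
\begin{proof}
Suppose that (i) of Definition~\ref{def:rule} fails for $v$. Then no marked node is within distance $64$ of $v$ in $H^+$. Take a path of at most $32$ edges from $v$ in $H$. Each of its edges $yu$ can be replaced by the walk $y,z(u),u$ in $H_1$, so its ends are within distance $64$ in $H_1$. No path of at most $64$ edges from $v$ in any $H_j$ contains a marked node. The five halvings therefore reduce the distance to at most $33$, $18$, $10$, $6$ and finally $4$.
\end{proof}

\begin{theorem}[\St]\label{thm:fast}
Suppose that $G$ has at most $M/\beta$ non-isolated vertices, where
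\[ \beta^{1/D^3}\ge(D\log n)^D\qquad\text{and}\qquad\beta^{D^k}>M. \]
Then \St finds the components of $G$ w.h.p.\ in $O(k)$ rounds and $O(M)$ memory.
\end{theorem}
\begin{proof}
We run $k+6h=7k$ phases and export. Each level uses $O(k\log n)$ tables, and $s_i$ satisfies (\ref{eq:s}) when $\beta_i\le M$. By Theorem~\ref{thm:table}, all tables are built in $O(k)$ rounds and memory $\sum_iO(k\log n)\,M/s_i^{1/4}=O(M)$. The input of a call depends only on $G$ and on the tables and random choices of earlier calls, so it is independent of the call's own table.

\emph{Nodes.} At most $M/\beta_i$ nodes of level $i$ ever exist. This is the hypothesis for $i=0$. A table of level $i$ has at most $2M/s_i^{D^5}=2M/\beta_i^{D^2}$ high vertices, so the number of nodes of level $i+1$ is at most
\[ O(k\log n)\cdot M/\beta_i^{D^2}\le M/\beta_i^{D}=M/\beta_{i+1}. \]
In particular, every level with $\beta_i>M$ is empty. This includes the top level.

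\emph{Edges.} We show by induction that $F$ has at most $2M$ edges. Step~1 is allowed because $w\ge\beta_i^{3/D}=s_i^{3D^2}$. It has $N\le M/\beta_i$ and $I\le4M$, so $H_1$ has at most
\[ N+Nw^{10}+5I/w=O(M/\beta_i^{1/20}) \]
edges. Step~2 multiplies this by at most $\Delta_0^{10}=\beta_i^{600/D}$, and step~3 adds at most $N$ edges. Level $i$ therefore adds at most $M/\beta_i^{1/40}$ edges in a phase. The sum over all levels and all $7k$ phases is at most $M$.

The incidences of step~1 number $O(M)$ over all levels together. All other working memory at level $i$ is $O(M/\beta_i^{1/40})$. So a phase takes $O(1)$ rounds and $O(M)$ memory. Since the top level is empty, Theorem~\ref{thm:general} shows that the export step turns every component into a single vertex.
\end{proof}

\section{Scaling to Arbitrary Inputs}
\label{sec:scaling}

Theorem~\ref{thm:fast} needs a large initial budget and a bound on the diameter. We now remove both requirements.

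\begin{theorem}[Main theorem]\label{thm:main}
Fix $\delta\in(0,1)$. Let a graph have $n$ vertices, $m$ edges and largest component diameter $d\ge1$, and let $n+m\le M\le n^2$. Put
\[ \mu=2M/n,\qquad L=\max\{1,\log\log_\mu n\}. \]
There is a randomized algorithm that uses $O(n^\delta)$ words per machine and $O(M)$ words in total, does not know $d$, never returns a wrong answer, and finds the connected components w.h.p.\ in
\[ O(\log d+\sqrt L) \]
rounds. In particular, $O(\log d+\sqrt{\log\log n})$ rounds suffice with $O(n+m)$ memory and communication per round.
\end{theorem}

The two subsections below form the proof.

\subsection{Building the Initial Budget}
Suppose first that we know an integer $k=O(\log n)$ with $k\ge\max\{k_0,\sqrt L,\log d\}$. Put $D=2^k$, $b=D\mu$ and $\beta=b^{D^6}$. The algorithm has three stages. Each takes $O(k)$ rounds and $O(M)$ memory. Throughout, we record the vertex into which each original vertex has been merged, and we set isolated vertices aside as finished components.
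\begin{enumerate}
\item Apply Lemma~\ref{lem:basic}(a) $O(k)$ times, until at most $n/(2D)=M/b$ non-isolated vertices remain.
\item Run $k+6\cdot600k$ phases of \Sd with $M'=M$, and export. By Theorems~\ref{thm:general} and~\ref{thm:degree}, at most $M/\beta$ non-isolated vertices remain.
\item Apply Theorem~\ref{thm:fast} to the resulting graph.
\end{enumerate}

It remains to check the two conditions on $\beta$. As $k^2\ge L$, we have $\log_\mu n\le2^{k^2}=D^k$. Hence $\log n\le\mu D^k\le b^k$, and
\[ (D\log n)^D\le b^{(k+1)D}\le b^{D^3}=\beta^{1/D^3}. \]
Also $\mu^{D^k}\ge\max\{\mu,n\}$ and $\beta\ge\mu^2$, so $\beta^{D^k}\ge\mu n>M$.

\subsection{Unknown Diameter}
Start with $k=\max\{k_0,\lceil\sqrt L\,\rceil\}$, and double $k$ after each unsuccessful attempt. An attempt is abandoned if it is about to exceed its memory or its $O(k)$ rounds.

Whatever the value of $k$ and the random choices, an attempt merges only vertices of the same component. Its answer is therefore correct exactly when no input edge joins two different classes, which we check in $O(1)$ rounds. The first attempt with $2^k\ge d$ succeeds w.h.p. The costs up to that attempt form a geometric series with sum $O(\log d+\sqrt L)$. If $k$ ever exceeds $2(k_0+\log n)$, we start over. This completes the proof of Theorem~\ref{thm:main}.\hfill$\square$

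\section{Conclusions and Future Work}
\label{sec:conclusions}

The additive $\log\log n$ term is not necessary for connectivity with linear communication and sublinear machines: $O(\log d+\sqrt{\log\log n})$ rounds suffice on every graph. The result is asymptotic. Its constants are very large, and we have not implemented the algorithm.

We fall short of the natural goal, which is $O(\log d)$ rounds for every $d$. Theorem~\ref{thm:main} reaches it when $d\ge2^{\sqrt{\log\log n}}$, and for smaller $d$ we neither prove nor refute it. The square root balances two costs. A table that raises budgets to the power $2^k$ uses a counter with $\Theta(k)$ digits, each of which takes a phase, and there are then $(\log\log n)/k$ levels to climb. Building such tables in $o(k)$ rounds would be one way to improve the bound. It would also be interesting to make the algorithm deterministic.

\clearpage
\onecolumn
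\appendices

\section{Proof of Theorem~\ref{thm:table}}
\label{app:table}

\noindent{\bf Theorem~\ref{thm:table} (restated).} \emph{If $(D\log n)^D\le s\le\sqrt M$, a valid label table with $|W|\le2M/s^{D^5}$ can be built w.h.p.\ in $O(k)$ rounds and $O(M/s^{1/4})$ further memory.}

\medskip
\paragraph{Construction} Put $B=s^{D^5}$. By the Chernoff bound, $S$ has w.h.p.\ at most $2M/s$ edges, and so at most $4M/s$ non-isolated vertices. From now on we consider only these vertices. Run \Sd on $S$ with $M'=4M/\sqrt s$, $b=\sqrt s$ and $h=600k$, for $t_1$ phases, where
\[ t_0=k+6h,\qquad q=5k+5,\qquad t_1=t_0+h+q\le10^4k. \]
Keep every $F_t$ and $\varphi_t$. By Theorem~\ref{thm:degree}, there are at most $M'/b^{D^6}\le M/B$ nodes of the top level.

For a set $X$ of vertices, define
\[ \Gamma_t^\rho(X)=\{x':\ \dist_{F_t}(\varphi_t(x),\varphi_t(x'))\le\rho\text{ for some }x\in X\}, \]
and write $\Gamma_t^\rho(x)$ when $X=\{x\}$. For a set $\sigma=\{\sigma_1<\dots<\sigma_j\}\subseteq\{t_0+1,\dots,t_1\}$ of phases, define
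\[ U_\sigma(X)=\Gamma^4_{\sigma_j}\bigl(\cdots\Gamma^4_{\sigma_2}(\Gamma^4_{\sigma_1}(X))\cdots\bigr),\qquad U_\emptyset(X)=X. \]
These operators are monotone in $X$, commute with unions, and never leave the components of $G$ that meet $X$.

Now draw a uniformly random order of the vertices. The set $W$ consists of the first $\lfloor M/B\rfloor$ vertices and the hosts of the top-level nodes, so $|W|\le2M/B$. The list $A(x)$ contains
\begin{itemize}
\item for every $\sigma$, the first $s^{1/6}$ vertices of $U_\sigma(\Gamma_{t_0}^{16}(x))$, or all of them if there are fewer; and
\item the host of a top-level node within distance $16$ of $\varphi_{t_1}(x)$ in $F_{t_1}$, if there is one.
\end{itemize}

\paragraph{Cost} There are $2^{h+q}\le D^{610}$ sets $\sigma$, so $|A(x)|\le s$. The first $s^{1/6}$ elements of a union are determined by the first $s^{1/6}$ elements of its parts. For a fixed $\sigma$, we can therefore start from the lists $\{x\}$ and process $\sigma_j,\sigma_{j-1},\dots,\sigma_1$ in this order. To process phase $t$, we gather the lists at the nodes $\varphi_t(x)$, pass them four hops in $F_t$, and hand them back to the vertices, truncating after every step. A last pass of $16$ hops in $F_{t_0}$ gives the required lists. This takes $O(k)$ rounds. Treating all $\sigma$ in parallel takes memory $O(kM'+D^{610}s^{1/6}M')=O(M/s^{1/4})$.

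\paragraph{Validity} Fix a vertex $a$, and let $x$ be any vertex with $\dist_S(x,a)\le D$. If $\varphi_{t_1}(a)$ is at the top level, then by Lemma~\ref{lem:paths} there is a top-level node within distance $15$ of $\varphi_{t_1}(x)$. So $A(x)$ contains a high vertex, and $c(a)$ can be arbitrary.

Otherwise the image of $a$ never reaches the top level. Put $X=\Gamma_{t_0}^{32}(a)$. Lemma~\ref{lem:paths} at time $t_0$ gives
\begin{equation}\label{eq:start}
a\in\Gamma_{t_0}^{16}(x)\subseteq X .
\end{equation}
The level of the image of $a$ rises fewer than $h$ times. Among the last $h+q$ phases there are therefore $q$ phases $p_1<\dots<p_q$ in which it is quiet. We claim that
\begin{equation}\label{eq:carry}
U_{\{p_1,\dots,p_{j-1}\}}(X)\subseteq\Gamma^4_{p_j}(a)\qquad(1\le j\le q).
\end{equation}
For $j=1$, the left side is $\Gamma_{t_0}^{32}(a)$. For $j>1$, it is contained in $\Gamma^4_{p_{j-1}}(\Gamma^4_{p_{j-1}}(a))\subseteq\Gamma^8_{p_{j-1}}(a)$, by induction. Distances never increase, so in both cases the images of its vertices are within distance $32$ of the image of $a$ when phase $p_j$ begins. Since the image of $a$ is quiet in that phase, Lemma~\ref{lem:phase} gives (\ref{eq:carry}).

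For $0\le i<2^q$, let $\sigma(i)$ contain $p_j$ exactly when the $j$th least significant binary digit of $i$ is $1$, and put $K_i=U_{\sigma(i)}(\{a\})$. Passing from $i$ to $i+1$ replaces an initial segment $\{p_1,\dots,p_{j-1}\}$ by $\{p_j\}$ and keeps all later phases. Applying the operators of those later phases to both sides of (\ref{eq:carry}) gives $U_{\sigma(i)}(X)\subseteq K_{i+1}$. With (\ref{eq:start}), we obtain
\begin{equation}\label{eq:nest}
K_i\ \subseteq\ U_{\sigma(i)}(\Gamma_{t_0}^{16}(x))\ \subseteq\ K_{i+1},
\end{equation}
where the second inclusion is for $i<2^q-1$. The sets $K_i$ depend neither on $x$ nor on the random order. There are two cases.

\emph{Case 1: $|K_{i+1}|\le s^{1/8}|K_i|$ for some $i$.} Fix the least such $i$, and let $c(a)$ be the first vertex of $K_i$. The first $s^{1/6}$ vertices of $K_{i+1}$ all miss $K_i$ with probability at most $\exp(-s^{1/6-1/8})$. So w.h.p.\ $c(a)$ is among them. By (\ref{eq:nest}), it is then among the first $s^{1/6}$ vertices of the middle set, and hence in $A(x)$, for every $x$ under consideration.

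\emph{Case 2: there is no such $i$.} Since $2^q=32D^5$, the last set $K_{2^q-1}$ has size at least $s^{(2^q-1)/8}\ge B^2$. There are at most $M$ vertices, so $B\le M$, and this set misses the first $\lfloor M/B\rfloor$ vertices with probability at most $\exp(-(B^2/M)\lfloor M/B\rfloor)\le\exp(-B/2)$. By the first inclusion of (\ref{eq:nest}), w.h.p.\ the first vertex of $U_{\sigma(2^q-1)}(\Gamma_{t_0}^{16}(x))$ is high for every $x$ under consideration. That vertex belongs to $A(x)$.

A union bound over $a$ completes the proof.\hfill$\square$

\section{Proof of Theorem~\ref{thm:compress}}
\label{app:compress}

\noindent{\bf Theorem~\ref{thm:compress} (restated).} \emph{Consider a set system with at most $N$ clients, at most $N$ servers and $I$ incidences, an independent table with parameter $s$, and $w\ge s^{3D^2}$. In $O(1)$ rounds and $O(I+Nw^{10})$ further memory, we can mark some clients and find an admissible map $z$ and sets $Z(y)$ of size at most $w^{10}$ such that, w.h.p., at most $5I/w$ incidences $(y,u)$ with $y$ unmarked have $z(u)\notin Z(y)$.}

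\medskip
\paragraph{Construction} For a server $u$, let $A(u)$ be the list of its host. Each sample below consists of $w^3$ independent uniform draws, with replacement, and is drawn afresh.
\begin{enumerate}
\item Each client $y$ samples its servers, and lets $Z_1(y)$ be the union of their lists $A(u)$. If $Z_1(y)$ contains a high vertex, then $y$ is marked with it and removed from the system. A server left with no client keeps $z(u)=u$ and is removed too.
\item Each server $u$ samples its clients, and lets $A_2(u)$ be the union of their sets $Z_1(y)$.
\item Each client $y$ samples its servers, and lets $Z_3(y)$ be the union of their sets $A_2(u)$.
\item Each server $u$ samples its clients. It chooses a vertex $\zeta(u)\in A_2(u)$ that lies in $Z_3(y)$ for the largest number of draws $y$.
\end{enumerate}
Finally, for each chosen vertex $v$, fix one server $\pi(v)$ that chose it. Put $z(u)=\pi(\zeta(u))$, and let $Z(y)$ be the image under $\pi$ of the chosen vertices in $Z_3(y)$.

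Every set above stays within the component of its owner, so $z$ is admissible. We have $|Z_1(y)|\le w^4$, $|A_2(u)|\le w^7$ and $|Z_3(y)|\le w^{10}$. Step~4 makes at most $w^{10}$ membership queries per server. This gives the bounds on rounds and memory. It remains to show that $\zeta(u)\in Z_3(y)$ for all but $5I/w$ of the incidences with $y$ unmarked.

\paragraph{A few ancestors cover each client} Fix a breadth-first search tree in each component of $G$, independently of the table. Its depth is at most $D$. A vertex counts as its own ancestor, and the ancestors of a server are those of its host. Thus a server has at most $D+1$ ancestors. Put $\kappa=s^{2D^2}$.

\begin{lemma}\label{lem:kernel}
W.h.p., every unmarked client $y$ has a set $K(y)$ of at most $\kappa$ vertices, none a proper ancestor of another, such that
\begin{enumerate}
\item[(a)] $c(a)\in Z_1(y)$ for every $a\in K(y)$; and
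\item[(b)] all but at most $|Y|/w$ servers of $y$ have an ancestor in $K(y)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $R$ be the set of hosts of the servers that $y$ sampled in step~1. They lie in one tree. Call a vertex \emph{rich} if it belongs to $R$, or if it has at least $s^{2D}$ children whose subtrees meet $R$. Let $K(y)$ consist of the rich vertices with no rich proper ancestor. Every vertex of $R$ has an ancestor in $K(y)$.

The vertices of $K(y)$ are the leaves of the subtree that they form together with their ancestors. An internal vertex of this subtree is not rich, so it has fewer than $s^{2D}$ children in the subtree. Hence $|K(y)|\le(s^{2D})^D=\kappa$.

For (a), condition on $R$, which is independent of the table. A vertex $a\in K(y)\setminus R$ is joined to $R$ by $s^{2D}$ edge-disjoint tree paths, each of length at most $D$. Each path is contained in $S$ with probability at least $s^{-D}$, independently of the others. The probability that none is contained in $S$ is at most $\exp(-s^D)$. So w.h.p.\ every $a\in K(y)$ has some $x\in R$ with $\dist_S(x,a)\le D$. The table is valid w.h.p., so $A(x)$ contains $c(a)$ or a high vertex. As $y$ is unmarked and $A(x)\subseteq Z_1(y)$, we get $c(a)\in Z_1(y)$.

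For (b), consider any fixed set of at most $\kappa$ vertices in which more than $|Y|/w$ servers of $y$ have no ancestor. The probability that all $w^3$ draws have an ancestor in this set is at most $\exp(-w^2)$. There are at most $(n+1)^\kappa$ such sets, and $w\ge\kappa s^{D^2}$. So w.h.p.\ $K(y)$ is not one of them.
\end{proof}

From now on we consider only unmarked clients, and condition on the table and on an outcome of step~1 for which Lemma~\ref{lem:kernel} holds. For an incidence $(y,u)$, let $a(y,u)$ be the ancestor of $u$ in $K(y)$, if there is one. It is undefined for at most $I/w$ incidences.

\paragraph{Each server has one good name} Call an ancestor $a$ of $u$ \emph{frequent} if $a(y,u)=a$ for at least a fraction $1/(w(D+1))$ of the clients $y$ of $u$. Let $a^*(u)$ be the frequent ancestor closest to the root, if there is one. The sample of step~2 misses all clients with $a(y,u)=a^*(u)$ with probability at most $\exp(-w^2/(D+1))$. By Lemma~\ref{lem:kernel}(a), therefore, w.h.p.
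\begin{equation}\label{eq:a2}
c(a^*(u))\in A_2(u)\qquad\text{whenever $a^*(u)$ is defined.}
\end{equation}

Call an incidence $(y,u)$ \emph{regular} if $a(y,u)$ is defined and is a frequent ancestor of $u$. A server has at most $D+1$ ancestors, so the infrequent ones account for at most a fraction $1/w$ of its clients. Hence all but $2I/w$ incidences are regular.

If $(y,u)$ is regular, then $a^*(u)$ is an ancestor of $a(y,u)\in K(y)$. For a fixed client $y$, the vertex $a^*(u)$ therefore takes at most $\kappa(D+1)$ values over the regular incidences of $y$. The values taken by fewer than $|Y|/(w\kappa(D+1))$ servers of $y$ account for at most $|Y|/w$ of these incidences. Any other value is taken by a server sampled in step~3, except with probability $\exp(-w^2/(\kappa(D+1)))\le\exp(-w)$. By (\ref{eq:a2}), its name then lies in $Z_3(y)$. So w.h.p.\ all but $3I/w$ incidences $(y,u)$ satisfy
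\begin{equation}\label{eq:planted}
a^*(u)\text{ is defined and }c(a^*(u))\in A_2(u)\cap Z_3(y).
\end{equation}

\paragraph{The chosen name is almost as good} Condition on steps 1--3. For a server $u$ and a vertex $v\in A_2(u)$, consider the fraction of the clients $y$ of $u$ with $v\in Z_3(y)$. By Hoeffding's inequality, step~4 estimates it to within $1/w$, except with probability $2\exp(-2w)$. W.h.p.\ all these estimates are accurate. The fraction for $\zeta(u)$ is then at most $2/w$ below the fraction for any other vertex of $A_2(u)$, and in particular for $c(a^*(u))$ when it is defined. Summing over the servers and using (\ref{eq:planted}), at most $3I/w+2I/w$ incidences have $\zeta(u)\notin Z_3(y)$. For every other incidence, $z(u)\in Z(y)$.\hfill$\square$

\end{document}
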